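\documentclass[11pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\ep}{\epsilon}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\mg}{\overline{g}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newenvironment{proof}[1][Proof]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}
\newcommand{\heading}[1]{\refstepcounter{section}\bigskip\bigskip\pagebreak[3]
\noindent{\bf \thesection. #1}\par\nopagebreak\bigskip}

\begin{document}

\centerline{\bf \Large ON THE STABILITY OF SINGULAR COMPLEX CURVES}
\vspace{4pt}
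\centerline{\bf \Large UNDER THE MEAN CURVATURE FLOW}

\bigskip
\bigskip

\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract.} \ We prove that an unobstructed complex curve with only double points, in a compact K\"ahler surface or hyperk\"ahler 4-manifold, is dynamically stable under the mean curvature flow. Every weak flow in its homology class which starts close to it as a measure converges, through any singularities, to a complex curve. No bound on the curvature, genus or K\"ahler angle is assumed. The proof rests on a \L ojasiewicz inequality for integral varifolds near the curve. We also obtain a gap theorem for minimal surfaces near unobstructed curves with arbitrary singularities.

\heading{Introduction}

Let $(S,\rho)$ be a closed surface with an area form and let $M$ be a hyperk\"ahler 4-manifold. Donaldson \cite{Do} associated to this data a moment map flow of immersions $f:S\rightarrow M$. It takes the form
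\begin{equation} \label{Hflow}
\frac{\partial f}{\partial t}=\lambda\nabla\lambda+\lambda^2H, \qquad \lambda=\frac{d\mu}{\rho},
\end{equation}
where $d\mu$ is the induced area form and $H$ the mean curvature vector. Song and Weinkove \cite{SoWe} named it the H-flow and proved that it converges to a complex curve under a pinching condition. One of their motivations was the convergence problem for the mean curvature flow, which goes back to Yau's question on deforming surfaces into holomorphic ones (see \cite{Wa}).

The most basic case of this problem is the following. Complex curves minimize area in their homology class. If a surface has almost the same area, does it flow to a complex curve? The known results of this kind concern \emph{smooth} limits. Han and Li \cite{HaLi} treated K\"ahler-Einstein surfaces of positive scalar curvature, and Kunikawa and Takahashi \cite{KuTa} treated hyperk\"ahler 4-manifolds. In both cases the smallness required depends on the curvature of the initial surface. Tsai and Wang \cite{TsWa} proved that strongly stable minimal submanifolds attract their $C^1$ perturbations, and Lee \cite{Le} proved an analogue for the H-flow. The result closest to ours is that of Lotay and Schulze \cite{LoSc}, who extended the theorem of Tsai and Wang to weak flows.

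A family of complex curves usually contains singular members, and these results do not apply near them. The curvature of the nearby curves is unbounded, and at a cusp the tangent cone is a plane of multiplicity two. The flow can also become singular: Sz\'ekelyhidi \cite{Sz} produced neck pinches by perturbing fibers close to a nodal fiber of an elliptic K3 surface. In this paper we show that a large class of singular curves are nevertheless stable.

Let $(M,\mg,I,\omega)$ be a compact K\"ahler surface. A \emph{generalized surface} $\Sigma$ is an integral 2-varifold, with weight measure $\mu$, together with an integral 2-cycle $T$ such that $\|T\|\le\mu$. Any closed oriented immersed surface defines one. The \emph{excess} of $\Sigma$ is
$$\E=\mu(M)-\int_T\omega\ \ge 0.$$
A \emph{weak flow} starting at $\Sigma$ is an integral Brakke flow $(\mu_t)_{t\ge0}$ with $\mu_0=\mu$ such that, for almost every $t$, there is an integral cycle $T_t$ homologous to $T$ with $\|T_t\|\le\mu_t$. By Ilmanen's theorem \cite{Il} (see also \cite{LoSc}, Theorem 2.1), every integral cycle $T$ is the initial condition of a weak flow with $\mu_0=\|T\|$. We compare measures using the distance
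$$d(\mu,\mu')=\sup\Big\{\int\phi\, d\mu-\int\phi\, d\mu' \ \Big| \ \phi\in C^1(M),\ |\phi|\le1,\ |\nabla\phi|\le1\Big\}.$$
If $Z$ is a reduced complex curve with area measure $\mu_Z$, we say that $\Sigma$ is \emph{$\ep$-close} to $Z$ when $T$ is homologous to $Z$ and $d(\mu,\mu_Z)<\ep$.

We need one algebraic condition. For $p\in\Sing Z$, let $\mathcal{X}_p$ be the space of germs of holomorphic vector fields on $M$ at $p$. If $Z$ has multiplicity three or more at $p$, we require in addition that these fields and their first derivatives vanish at $p$. An \emph{obstruction} is a holomorphic section $s$ of $K_M$ over $Z\setminus\Sing Z$ such that
\begin{equation} \label{obstruction}
\oint_p \iota_Xs=0 \qquad \textrm{for all } p\in\Sing Z \textrm{ and } X\in\mathcal{X}_p,
\end{equation}
where the integral is taken over the link of $Z$ at $p$. We call $Z$ \emph{unobstructed} if either
\begin{enumerate}
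\item[(a)] every obstruction is zero; or
\item[(b)] $\mg$ is hyperk\"ahler and every obstruction is a constant multiple of the parallel holomorphic 2-form $\theta$.
\end{enumerate}
This is a form of the T-smoothness condition in the deformation theory of singular curves \cite{GLS}. A \emph{double point} is any singular point of multiplicity two, that is, a singularity $y^2=x^{k}$ with $k\ge2$.

\bigskip
\noindent
{\bf Theorem 1} \ \emph{Let $Z$ be an unobstructed reduced curve whose singularities are double points. There are positive constants $\ep_0$, $\beta$ and $C$ with the following property. If $\Sigma$ is $\ep$-close to $Z$ with $\ep\le\ep_0$, then every weak flow starting at $\Sigma$ converges to a complex curve $Z_\infty$, and for all $t>0$,}
$$d(\mu_t,\mu_Z)\le C\ep^{\beta}, \qquad d(\mu_t,\mu_{Z_\infty})\le Ct^{-\beta}.$$

The hypothesis holds for every nodal curve in a del Pezzo surface, with any K\"ahler metric, and for every irreducible nodal curve in a compact hyperk\"ahler 4-manifold. It also holds for irreducible plane curves of degree $d$ with any number of nodes and fewer than $3d$ ordinary cusps (Proposition \ref{propexamples}). The initial surface need not be symplectic or embedded. The same proof applies to the Special H-flow of \cite{SoWe} for as long as that flow exists (see the remark in section 6).

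Theorem 1 is deduced, by the method of Simon \cite{Si1}, from the second part of the next result. We set $\|H\|_{L^2}=\infty$ if the varifold has no generalized mean curvature in $L^2(\mu)$.

\bigskip
\noindent
{\bf Theorem 2} \ \emph{Let $Z$ be an unobstructed reduced curve. There are positive constants $\ep_1$, $C$ and $\beta<1/2$ such that the following hold for every generalized surface which is $\ep_1$-close to $Z$.
\begin{enumerate}
\item[(i)] $\E\le C\|H\|_{L^2}$.
\item[(ii)] If the singularities of $Z$ are double points, then $\E^{1-\beta}\le C\|H\|_{L^2}$.
\end{enumerate}}

Part (i) allows arbitrary singularities. It implies that a closed oriented minimal surface close to $Z$, of any genus, is a complex curve. In particular this holds for the stationary points of (\ref{Hflow}).

When all the curves in a homology class satisfy the hypothesis of Theorem 1, a bound on the area is the only assumption needed. We record two cases.

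\bigskip
\noindent
{\bf Theorem 3} \ \emph{Let $M$ be a K3 surface with any Ricci-flat K\"ahler metric. Suppose that $A\in H_2(M,\mathbb{Z})$ is either
\begin{enumerate}
\item[(i)] the fiber class of an elliptic fibration whose singular fibers are irreducible and nodal; or
\item[(ii)] the pull-back of the class of a line under a double cover $M\rightarrow\mathbb{CP}^2$ branched along a general sextic.
\end{enumerate}
Then there is $\ep>0$ such that every weak flow starting in the class $A$ with area less than $\omega\cdot A+\ep$ converges to a complex curve.}
\bigskip

These statements cannot be proved by a local regularity argument with uniform constants, as the following example shows.

\bigskip
\noindent
{\bf Theorem 4} \ \emph{There is a smoothly convergent sequence of Ricci-flat K3 surfaces $(M_j,\omega_j)$, each as in Theorem 3(i), such that the fiber class of $M_j$ contains a branched minimal sphere of area $\omega_j\cdot A+c_j$, where $c_j>0$ and $c_j\rightarrow0$.}
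\bigskip

These spheres converge to a cuspidal fiber, which is obstructed. Our results do not settle the stability question in general. We prove nothing about non-reduced or obstructed curves (which include the reducible curves in a K3 surface), and at points of multiplicity three or more we obtain only Theorem 2(i). We also do not claim that a weak flow remains symplectic or Lagrangian.

The idea of the proof is to avoid describing the surface near $\Sing Z$. The first variation of the excess along a holomorphic vector field is quadratic in the failure of the tangent planes to be complex, and it is positive if the field is expanding. We approximate $\Sigma$ by a local complex curve, up to a power of $\E$, and use an expanding field which is almost tangent to it. This bounds the excess near a double point by a small power of $\E$ times a quantity $\delta$ which is linear in the failure to be complex. Unobstructedness then bounds $\delta$ by $\|H\|_{L^2}$. Holomorphic vector fields were used in a related way, in the second variation, by Lawson and Simons \cite{LaSi}.

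The paper is arranged as follows. Section 2 contains the first variation formula. In section 3 we construct the approximating curve and estimate the excess away from its branch points, and in section 4 we treat the double points. Theorem 2 is proved in section 5, Theorems 1 and 3 in section 6, and Theorem 4 in section 7.

\heading{The first variation of the excess}

We regard $TM$ as a complex vector bundle with $i=I$, and $\omega(X,Y)=\mg(IX,Y)$. Let $\langle\cdot,\cdot\rangle$ be the Hermitian product which is complex linear in the first variable and has real part $\mg$. Fix an isometric embedding of $M$ in a Euclidean space and write $B_r(z)$ for Euclidean balls. We write $D_r$ for the disc of radius $r$ about $0\in\mathbb{C}$, and $\gamma=\|H\|_{L^2(\mu)}$.

A generalized surface determines a measure $W$ on the bundle of oriented 2-planes. At a point where the varifold has multiplicity $a$ and $T$ has multiplicity $b\le a$, we give the two orientations of the tangent plane the weights $(a\pm b)/2$. Then $W$ projects to $\mu$, and $\int_T\alpha=\int\alpha(e_1,e_2)\,dW$ for any 2-form $\alpha$, where $e_1,e_2$ is an oriented orthonormal basis of the plane. Put
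$$u=e_1-ie_2, \qquad v=e_1+ie_2.$$
Rotating the basis multiplies $u$ and $v$ by conjugate complex numbers of modulus one. We have
$$\langle u,v\rangle=0, \qquad |v|^2=2-2\omega(e_1,e_2), \qquad |u|^2=4-|v|^2.$$
Hence $\E=\E(M)$, where
$$\E(U)=\frac12\int_U|v|^2dW.$$
A $(2,0)$-form $\Omega$ satisfies $\Omega(u,v)=2i\,\Omega(e_1,e_2)$, so $|\Omega(e_1,e_2)|\le C|\Omega||v|$. If $F$ is a local holomorphic function and $d_\Sigma F$ is the restriction of $dF$ to the plane, then
\begin{equation} \label{dF}
|d_\Sigma F|^2=i\,dF\wedge d\ov{F}(e_1,e_2)+|dF(v)|^2.
\end{equation}

For a vector field $X$, write $\nabla X=\partial X+\dbar X$ for the decomposition into complex linear and antilinear parts. Since $M$ is K\"ahler, $\dbar$ is the usual Cauchy-Riemann operator. Let $X^\perp$ be the component of $X$ normal to the plane.

\begin{lemma}
If $\gamma<\infty$, then for every smooth vector field $X$,
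\begin{equation} \label{firstvar}
\re\int\langle\partial X(v)+\dbar X(u),v\rangle\,dW=-\int\mg(H,X^\perp)\,d\mu.
\end{equation}
Consequently, with $C$ depending on a bound for $\mu(M)$,
\begin{equation} \label{linear}
\left|\int\langle\dbar X(u),v\rangle\,dW\right|\le C\|X\|_{C^1}(\gamma+\E).
\end{equation}
\end{lemma}

\begin{proof}
Since $\omega$ is parallel,
\begin{align*}
\operatorname{div}_\Sigma X-(d\iota_X\omega)(e_1,e_2)&=\mg(\nabla_{e_1}X,e_1+Ie_2)+\mg(\nabla_{e_2}X,e_2-Ie_1)\\
&=\mg(\nabla_{e_1}X+i\nabla_{e_2}X,v),
\end{align*}
and $\nabla_{e_1}X+i\nabla_{e_2}X=\partial X(v)+\dbar X(u)$. Integrate, using that $T$ is a cycle and that $H$ is normal almost everywhere \cite{Br}. For (\ref{linear}), apply (\ref{firstvar}) to $X$ and $iX$. Q.E.D.
\end{proof}

We will use three known facts. The Euclidean mean curvature differs from $H$ by a bounded term, so the first two follow from their Euclidean versions.

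\medskip
\noindent
(F1) \ (Simon's monotonicity formula \cite{Si2}; see \cite{BiZh}, section 2.) If $\mu(M)$ is bounded and $\gamma$ and $r$ are small, then $C^{-1}r^2\le\mu(B_r(z))\le Cr^2$ for every $z\in\spt\mu$.

\medskip
\noindent
(F2) \ (Bi and Zhou \cite{BiZh}, Theorem 1.1.) There is $\ep_*>0$ such that if $z\in\spt\mu$, $r+\gamma\le\ep_*$ and $\mu(B_{2r}(z))\le(1+\ep_*)4\pi r^2$, then there is a conformal 2-bi-Lipschitz map $f$ of class $W^{2,2}$ from $D_r$ onto an open subset of $\spt\mu$. The varifold has multiplicity one on the image, and $f(D_{r/4})\supset\spt\mu\cap B_{r/8}(z)$.

\medskip
\noindent
(F3) \ Suppose generalized surfaces $\Sigma_j$ lie in a fixed homology class and $\E_j\rightarrow0$. Then along a subsequence $T_j$ converges to an effective holomorphic 1-cycle and $\mu_j$ converges to its area measure. Indeed, by the Federer-Fleming theorem there are limits with $\|T\|\le\mu$ and $\int_T\omega=\mu(M)$. So $\|T\|=\mu$ and $T$ is calibrated by $\omega$, and King's theorem \cite{Ki} applies.

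\heading{Approximation by a complex curve}

Theorem 2 will be proved by contradiction. In this section and the next two, we consider a sequence of generalized surfaces $\Sigma_j$ homologous to $Z$ with
\begin{equation} \label{standing}
d(\mu_j,\mu_Z)\rightarrow0, \qquad 0<\E_j\rightarrow0, \qquad \gamma_j^2\le\E_j.
\end{equation}
By (F3), $T_j\rightarrow Z$ as currents. By (F1), $\spt\mu_j$ eventually lies in any given neighborhood of $Z$. We omit the index $j$. All assertions are for large $j$, and the positive constants $C$ and $c$ are independent of $j$.

In case (b) of the definition of unobstructedness we first make a normalization. Let $\omega_1=\omega$, $\omega_2$, $\omega_3$ be the three K\"ahler forms. Fix a smooth function $\chi_0\ge0$ which vanishes near $\Sing Z$ but not on all of $Z$. The unit vector in the direction of $(\int_T\chi_0\omega_a)_{a=1,2,3}$ tends to $(1,0,0)$. We replace $I$ by the corresponding complex structure $I_j$, and $\omega$ and $\theta$ by its K\"ahler form and holomorphic 2-form. Then
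\begin{equation} \label{normalization}
\int_T\chi_0\,\theta=0.
\end{equation}
Since $\int_T\omega_2=\int_T\omega_3=0$, this does not decrease the excess. So (\ref{standing}) still holds, and it is enough to bound the new excess. The structures $I_j$ are fibers of the twistor family, so local $I$-holomorphic coordinates are smooth limits of $I_j$-holomorphic ones. We use the latter without changing notation.

Near any $p\in Z$ we choose holomorphic coordinates $(x,y)$, centered at $p$, on a neighborhood of a bidisc $\{|x|\le8,\ |y|\le R\}$. We arrange that in this bidisc $Z$ lies in $\{|y|\le R/2\}$ and is the zero set of a Weierstrass polynomial in $y$ whose degree $m$ is the multiplicity of $Z$ at $p$, and whose discriminant does not vanish for $x\neq0$. At a double point we arrange in addition that
\begin{equation} \label{doublechart}
Z=\{y^2=F_0(x)\}, \qquad \textrm{and } \mg \textrm{ is a multiple of the Euclidean metric at } p.
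\end{equation}
To do this, diagonalize the quadratic part of a defining function in a unitary frame, apply the preparation theorem, complete the square, and dilate.

Fix finitely many such charts, including one at each singular point, so that the sets $\{|x|<1\}$ cover $Z$. Let $n\ge1$ bound the orders of vanishing of the discriminants. As $\spt\mu$ avoids $\{|y|=R\}$, no cut-off in $y$ will be needed.

The next lemma is a quantitative form of the classical construction of a defining function from power sums, as in \cite{HaSh}. For $0\le k\le m$ define $S_k\in L^1(D_8)$ by
$$\int S_k\,\phi\,dA=\int_Ty^k\phi(x)\,\frac{i}{2}dx\wedge d\ov{x}.$$

\begin{lemma} \label{lemmaP}
In each chart there is a monic polynomial $P(x,y)$ of degree $m$ in $y$ with the following properties. Its coefficients are holomorphic on $D_8$ and converge locally uniformly to those of the Weierstrass polynomial of $Z$. The power sums $h_k$ of its roots satisfy $\|S_k-h_k\|_{L^1}\le C\E^{1/2}$ for $0\le k\le m$. Over $\{|x|\le3\}$,
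\begin{equation} \label{Pbounds}
\sup_{\spt\mu}|P|\le C\E^{1/16}, \qquad \int|d_\Sigma P|^2d\mu\le C\E^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
By the constancy theorem $S_0$ is an integer, and it equals $m$ since $T\rightarrow Z$. Integrating
$$d(y^k\phi\,dx)=y^k\phi_{\ov{x}}\,d\ov{x}\wedge dx+ky^{k-1}\phi\,dy\wedge dx$$
over $T$ shows that $\partial_{\ov{x}}S_k$ is a measure of mass at most $C\int|v|\,dW\le C\E^{1/2}$. Subtracting its Cauchy transform from $S_k$ gives a holomorphic function $h_k$ with $\|S_k-h_k\|_{L^1}\le C\E^{1/2}$. The $h_k$ converge to the power sums for $Z$ as distributions, hence locally uniformly. Let $P$ be the monic polynomial with power sums $h_1,\ldots,h_m$.

The Jacobian of $x$ on an oriented plane is
$$\Jac=\tfrac14\left(|dx(u)|^2-|dx(v)|^2\right)\ge-C|v|^2.$$
Let $\#(x)$ be the number of points of the varifold over $x$, counted with multiplicity. It is an integer which is at least $m$, and by the area formula
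$$\int(\#-m)\,dA=\int(|\Jac|-\Jac)\,dW\le C\E.$$
So the integral of $\#$ over $\{\#>m\}$ is at most $C\E$. Over almost every other $x$, all $m$ points count positively. They are therefore the roots of the monic polynomial with power sums $S_k(x)$, and at these points $|P|\le C\sum_k|S_k-h_k|$. It follows that $\int|P||\Jac|\,dW\le C\E^{1/2}$ over $D_7$. By (\ref{dF}),
\begin{equation} \label{Pdx}
\int_{|x|\le7}|P|^2|d_\Sigma x|^2d\mu\le C\E^{1/2}.
\end{equation}

Let $\chi(x)$ be a cut-off function supported in $D_7$ and equal to 1 on $D_6$. Stokes' theorem for $i\chi^2P\,d\ov{P}$, together with (\ref{dF}), gives
$$\int\chi^2|d_\Sigma P|^2d\mu\le C\E+C\int\chi|P|\,|d_\Sigma x|\,|d_\Sigma P|\,d\mu.$$
With (\ref{Pdx}), this proves the second estimate over $D_6$. Now take $\chi$ supported in $D_6$ and equal to 1 on $D_4$. Stokes' theorem for $i\chi|P|^2y\,d\ov{y}$ gives
$$\int\chi|P|^2|d_\Sigma y|^2d\mu\le C\E+C\int_{|x|\le6}\big(|d_\Sigma P|+|P|\,|d_\Sigma x|\big)d\mu\le C\E^{1/4}.$$
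Since $|d_\Sigma x|^2+|d_\Sigma y|^2\ge c$, we obtain $\int|P|^2d\mu\le C\E^{1/4}$ over $D_4$. Finally $P$ is uniformly Lipschitz, so by (F1) this integral is at least $c|P(z)|^4$ for any $z\in\spt\mu$ over $\{|x|\le3\}$. Q.E.D.
\end{proof}

In each chart define complex measures $\nu_k$ on $D_8$, for $0\le k<m$, by
$$\int\phi\,d\nu_k=\int\phi(x)\,y^k\,\ov{dx(u)}\,\langle\partial_y,v\rangle\,dW.$$
Applying (\ref{linear}) to $X=\phi(x)y^k\partial_y$ we obtain
\begin{equation} \label{dbarnu}
\left|\int\phi_{\ov{x}}\,d\nu_k\right|\le C\|\phi\|_{C^1}(\gamma+\E) \qquad \textrm{for } \phi\in C_c^1(D_8).
\end{equation}
Let $\|\cdot\|_*$ be the norm dual to $C^2_c(D_3)$, and set
\begin{equation} \label{delta}
\delta=\gamma+\E+\sum_{\rm charts}\ \sum_{k<m}\|\nu_k\|_*.
\end{equation}
Then $0<\delta\le C\E^{1/2}$.

Let $\Delta$ be the set of zeros in $D_4$ of the discriminant of $P$. It has at most $n$ points, counted with multiplicity, and they tend to $0$. It is empty if $m=1$.

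\begin{proposition} \label{propregular}
There are constants $N$ and $\sigma_0>0$, with $N$ depending only on $Z$ and the charts, such that if $\E^{1/N}\le\sigma\le\sigma_0$ then in each chart
$$\E\big(\{|x|\le2,\ \dist(x,\Delta)\ge\sigma\}\big)\le C\sigma^{-N}\delta^2.$$
\end{proposition}

\begin{proof}
Put $r=\sigma^{n+1}$. We write $a\lesssim b$ if $a\le Cr^{-l}b$ for an exponent $l$ depending only on $Z$ and the charts. By taking $N$ large and $\sigma_0$ small, we may assume that each of the finitely many quantities below which is $\lesssim\E^{1/(16m)}$ is less than $r^4$. Fix $x_0$ with $|x_0|\le2$ and $\dist(x_0,\Delta)\ge\sigma$, and let $U_t=\{|x-x_0|<tr^3\}$.

\medskip
\noindent
\emph{Step 1. The surface has $m$ sheets over $U_1$.} \ The discriminant of $P$ at $x_0$ has modulus at least $c\sigma^n$. So the points $z_1,\ldots,z_m$ of $Y=\{P=0\}$ over $x_0$ are $c\sigma^n$-separated, and $|P_y|\ge c\sigma^n$ at each of them. For small $\sigma_0$, the balls $B_{8r}(z_a)$ are disjoint, $|P_y|\ge r$ on them, and $Y$ meets each in a disc with second fundamental form bounded by $C\sigma/r$. Over $U_1$, the curve $Y$ consists of graphs $y=Y_a(x)$ contained in $B_{Cr^2}(z_a)$.

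By (\ref{Pbounds}), every point of $\spt\mu$ over $\{|x|\le3\}$ is within $C\E^{1/(16m)}\le r^4$ of a point of $Y$ with the same $x$-coordinate. Let $m_a$ be the degree over $U_1$ of the part of $T$ near $z_a$. Comparing $S_k$ with $h_k$ gives
$$\Big\|\sum_a(m_a-1)Y_a^k\Big\|_{L^1(U_1)}\le C\E^{1/(16m)}, \qquad 0\le k<m.$$
Inverting the Vandermonde matrix, we find $|m_a-1|\lesssim\E^{1/(16m)}$. Hence $m_a=1$.

Nearest point projection to $Y$ moves $\spt\mu\cap B_{6r}(z_a)$ by at most $Cr^4$, which is much smaller than the radius of $U_1$. In $B_{4r}(z_a)$ it pushes $T$ forward to an integer multiple of $Y$, and this integer is $m_a=1$. For a cut-off function $0\le\chi\le1$ supported in $B_{3r}(z_a)$, the homotopy formula and (F1) give
$$\int\chi\,d\mu\le\E+\int_T\chi\,\omega\le\E+\int_Y\chi\,\omega+Cr^6\sup|\nabla\chi|.$$
So for small $\sigma_0$, (F2) applies at a point of $\spt\mu$ within $Cr^2$ of $z_a$. We obtain conformal parametrizations $f_a:D_r\rightarrow M$. By the constancy theorem and $m_a=1$, we may orient them so that they parametrize $T$.

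\medskip
\noindent
\emph{Step 2. The sheets are almost holomorphic graphs.} \ Regard $f_a$ as a map to $\mathbb{C}^2$, let $z$ now denote the conformal parameter, and write the induced metric as $e^{2\varphi}|dz|^2$. Then
$$\partial_zf_a=\tfrac12e^\varphi u, \qquad \psi_a:=\partial_{\ov{z}}f_a=\tfrac12e^\varphi v.$$
The excess of the sheet is $2\int|\psi_a|^2dA$. Since $M$ is K\"ahler, the mean curvature equation reads
\begin{equation} \label{mceq}
\partial_z\psi_a+\Gamma(f_a)(\partial_zf_a,\psi_a)=\tfrac14e^{2\varphi}H,
\end{equation}
where $\Gamma$ denotes the holomorphic Christoffel symbols. As $f_a$ is Lipschitz and $\gamma\le\E^{1/2}$, we get $\|\psi_a\|_{W^{1,2}(D_{3r/4})}\lesssim\E^{1/2}$. Subtracting the Cauchy transform of a cut-off of $\psi_a$, we can write $f_a=f_a^0+f_a^1$ on $D_{r/2}$, where $f_a^0$ is holomorphic and
\begin{equation} \label{f1}
\|f_a^1\|_{L^\infty}+\|df_a^1\|_{L^4}\lesssim\E^{1/2}.
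\end{equation}

On $\partial D_{r/3}$ the function $x\circ f_a$ avoids $U_1$ and winds once around it. So $x\circ f_a^0$ takes each value in $U_{3/4}$ exactly once in $D_{r/3}$. By the Cauchy estimates, the derivatives of its inverse are $\lesssim1$ on $U_{1/2}$. We use $x\circ f^0_a$ as a new conformal parameter, still called $z$. Then on $U_{1/2}$,
$$f_a(z)=(z,y_a(z))+f_a^1(z),$$
and (\ref{mceq}) and (\ref{f1}) continue to hold. The functions $y_a$ are holomorphic, their derivatives are $\lesssim1$, and $|y_a-y_b|\ge cr$ for $a\ne b$. The images of these maps cover the part of $\spt\mu$ over $U_{1/4}$.

\medskip
\noindent
\emph{Step 3. The estimate.} \ Let $\langle\cdot,\cdot\rangle_a$ and $\Gamma_a$ be the metric and the Christoffel symbols at $(z,y_a(z))$, and let $\xi_a=(1,y_a')$. Since $\psi_a=\partial_{\ov{z}}f_a^1$, replacing $f_a$ by $f_a^0$ in an expression which is linear in $\psi_a$ produces an error which is quadratic in $f_a^1$ and $df_a^1$. Thus (\ref{mceq}), (\ref{f1}) and $\langle u,v\rangle=0$ give
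\begin{equation} \label{frozen}
\|\partial_z\psi_a+\Gamma_a(\xi_a,\psi_a)\|_{L^2}\lesssim\gamma+\E, \qquad \|\langle\xi_a,\psi_a\rangle_a\|_{L^1}\lesssim\E.
\end{equation}
In the same way, for $\phi$ supported in $U_{1/4}$,
$$\Big|\int\phi\,d\nu_k-4\sum_a\int\phi\,y_a^k\,\langle\partial_y,\psi_a\rangle_a\,dA\Big|\lesssim\|\phi\|_{C^1}\,\E.$$
Inverting the matrix $(y_a^k)$, we see that $\langle\partial_y,\psi_a\rangle_a$ has norm $\lesssim\delta$ in the dual of $C_c^2(U_{1/4})$. Since $\partial_y$ and $\xi_a$ form a frame, the second estimate of (\ref{frozen}) shows that the same is true of $\psi_a$. In particular $\psi_a$ is $\lesssim\delta$ in $H^{-4}(U_{1/4})$.

The operator in (\ref{frozen}) has smooth coefficients whose derivatives are $\lesssim1$. Five applications of the interior estimate for $\partial_z$ give
\begin{equation} \label{W12}
\|\psi_a\|_{W^{1,2}(U_{1/8})}\lesssim\delta.
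\end{equation}
So the excess over $U_{1/16}$ is $\lesssim\delta^2$. The region in the statement is covered by $Cr^{-6}$ such discs. Increasing $N$ if necessary completes the proof. Q.E.D.
\end{proof}

Taking $\sigma$ to be fixed, we see that for each compact set $K\subset M\setminus\Sing Z$,
\begin{equation} \label{compactK}
\E(K)\le C_K\,\delta^2.
\end{equation}

\heading{The excess near a double point}

The estimate in this section does not use the hypothesis that $Z$ is unobstructed.

\begin{proposition} \label{propcore}
There is $\beta\in(0,1/2)$, depending only on $n$ and $N$, such that in the chart at a double point
$$\E(\{|x|\le1\})\le C\E^\beta\delta.$$
\end{proposition}

\begin{proof}
Write $P=w^2-F(x)$, where $w=y-a(x)$. By (\ref{doublechart}), $a\rightarrow0$ and $F\rightarrow F_0$. We work in the coordinates $(x,w)$. The set $\Delta$ consists of the zeros of $F$.

We begin by choosing a scale at which these zeros form well separated clusters. Let
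$$\tau=\frac{1}{16n(N+1)}, \qquad \eta_l=\E^{\tau^l/16} \quad \textrm{for } 0\le l\le n^2.$$
There are fewer than $n^2$ distances between the zeros, so for some $l<n^2$ none of them lies in $(\eta_l,\eta_{l+1})$. Put $\eta=\eta_l$ and $\sigma=\eta^{4\tau}$. Any two zeros are at distance at most $\eta$ or at least $\eta^\tau$. Also
$$\E^{1/16}\le\eta, \qquad \E^{1/N}\le\sigma\rightarrow0, \qquad \sigma^{-N-1}=\eta^{-1/(4n)}.$$

Let $x_1,\ldots,x_k$ be one cluster, listed with multiplicity, and write $F=q\prod_{i\le k}(x-x_i)$. We work over the disc $|x-x_1|\le3\sigma$. The other zeros are at distance at least $\eta^\tau/2$ from it, so
\begin{equation} \label{qbounds}
|q|\ge c\eta^{n\tau}, \qquad |q'/q|\le C\eta^{-\tau}, \qquad |(q'/q)'|\le C\eta^{-2\tau},
\end{equation}
while $q$ and $q'$ are bounded. Collapse the cluster by setting
$$Q=w^2-q(x)(x-x_1)^k.$$
Then $\|Q-P\|_{C^1}\le C\eta$. By (\ref{Pbounds}), on the part of $\spt\mu$ over the disc,
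\begin{equation} \label{Qbounds}
|Q|\le C\eta, \qquad \int|d_\Sigma Q|^2d\mu\le C\eta^2, \qquad |w|\le C\eta^{2\tau}.
\end{equation}
Define a holomorphic vector field
$$X=(x-x_1)\,\partial_x+\frac{b}{2}\,w\,\partial_w, \qquad b=k+(x-x_1)\frac{q'}{q}.$$
It satisfies $X(Q)=bQ$. We need two properties of $X$.

First, $X$ is expanding. By (\ref{qbounds}) and (\ref{Qbounds}), on $\spt\mu$ its coordinate derivative is the diagonal matrix with entries $1$ and $k/2$, up to an error $O(\eta^\tau)$. On this set $|X|\rightarrow0$ and, by (\ref{doublechart}), the metric tends to a multiple of the Euclidean one. Hence
\begin{equation} \label{expanding}
\re\langle\partial X(v),v\rangle\ge\tfrac14|v|^2.
\end{equation}

Second, $X$ is almost tangent to $\Sigma$:
\begin{equation} \label{tangent}
\|X^\perp\|_{L^2(\mu)}\le C\eta^{1/(2n)}.
\end{equation}
To see this, consider first the points where $|w|\ge\eta^{1/2}$, so that $|dQ|\ge c\eta^{1/2}$. The vector $X$ is within $C|Q|/|dQ|$ of the plane $\ker dQ$, and the angle between $\ker dQ$ and the tangent plane of $\Sigma$ is at most $C|d_\Sigma Q|/|dQ|$. So
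$$|X^\perp|\le C\eta^{-1/2}(|Q|+|d_\Sigma Q|),$$
which has $L^2$ norm at most $C\eta^{1/2}$. At the remaining points $|q||x-x_1|^k\le C\eta$. Then (\ref{qbounds}) gives $|x-x_1|^k\le C\eta^{1/2}$, so $|X|\le C\eta^{1/(2n)}$. This proves (\ref{tangent}).

Now apply (\ref{firstvar}) to $\chi(x)X$, where $\chi$ equals 1 for $|x-x_1|\le2\sigma$, vanishes for $|x-x_1|\ge3\sigma$, and has $|\nabla\chi|\le C/\sigma$. Let $\mathcal{A}$ be the region over the annulus between these radii. Since $|\langle e_1,v\rangle|=|\langle e_2,v\rangle|=|v|^2/2$, we have
$$|\langle X,v\rangle|\le|X^\perp||v|+C|v|^2.$$
Therefore, by (\ref{expanding}),
$$\frac14\int\chi|v|^2dW\le\frac{C}{\sigma}\left(\|X^\perp\|_{L^2}\,\E(\mathcal{A})^{1/2}+\E(\mathcal{A})\right)+\gamma\|X^\perp\|_{L^2}.$$
The annulus is at distance at least $\sigma$ from $\Delta$, so Proposition \ref{propregular} applies to $\mathcal{A}$. Using (\ref{tangent}) and $\gamma\le\delta\le C\eta$, we find
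$$\E(\{|x-x_1|\le2\sigma\})\le C\sigma^{-N-1}\left(\eta^{1/(2n)}+\delta\right)\delta\le C\eta^{1/(4n)}\delta.$$

We sum over the clusters. By Proposition \ref{propregular}, the rest of $\{|x|\le1\}$ has excess at most $C\sigma^{-N}\delta^2$, which obeys the same bound. Since $\eta\le\eta_{n^2}$, the result follows with $\beta=\tau^{n^2}/(64n)$. Q.E.D.
\end{proof}

\heading{The \L ojasiewicz inequality}

\begin{proposition} \label{propdelta}
If $Z$ is unobstructed, then $\delta\le C\gamma$.
\end{proposition}

\begin{proof}
Otherwise $\gamma/\delta\rightarrow0$ along a subsequence. We will extract an obstruction. To an oriented plane associate the $(2,0)$-form
$$\kappa(X_1,X_2)=\langle X_1,u\rangle\langle X_2,v\rangle-\langle X_2,u\rangle\langle X_1,v\rangle.$$
It does not depend on the choice of basis, and $\kappa(u,X)=|u|^2\langle X,v\rangle$.

Near any smooth point of $Z$ we can use the proof of Proposition \ref{propregular} with $\sigma$ fixed. The maps $f_a$ converge in $W^{1,4}$ to holomorphic parametrizations of $Z$. By (\ref{W12}) and Rellich's theorem, a subsequence of $\psi_a/\delta$ converges strongly in $L^4$. The limit is normal to $Z$, because $\langle\partial_zf_a,\psi_a\rangle=0$. Passing to a diagonal subsequence, we obtain an $L^2_{\rm loc}$ section $s$ of $K_M$ over $Z\setminus\Sing Z$ such that the projection of $\delta^{-1}\kappa\,W$ to $M$ converges to $s\,\mu_Z$ away from $\Sing Z$. The strong convergence has two consequences. If $X$ is a smooth vector field which is holomorphic near $\Sing Z$, then
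\begin{equation} \label{limit}
\delta^{-1}\int\langle\dbar X(u),v\rangle\,dW\longrightarrow\frac14\int_Zs(u,\dbar X(u))\,d\mu_Z.
\end{equation}
Moreover,
\begin{equation} \label{szero}
\textrm{if } s=0, \textrm{ then } \E(K)=o(\delta^2) \textrm{ for every compact } K\subset M\setminus\Sing Z.
\end{equation}
(In case (b), $X$ is replaced on the left of (\ref{limit}) by fields $X_j\rightarrow X$ which have the same coordinate expression as $X$ near $\Sing Z$.)

The measures $\delta^{-1}|v|^2W$ have mass at most 2. By (\ref{compactK}) and Proposition \ref{propcore}, they can accumulate only over the points where $Z$ has multiplicity three or more. Suppose that the germ of $X$ at each singular point $p$ lies in $\mathcal{X}_p$. Then $\partial X$ vanishes at the points of multiplicity three or more, so $\delta^{-1}\int\langle\partial X(v),v\rangle\,dW\rightarrow0$. Dividing (\ref{firstvar}) by $\delta$, for $X$ and for $iX$, we obtain
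\begin{equation} \label{weakhol}
\int_Zs(u,\dbar X(u))\,d\mu_Z=0.
\end{equation}

In coordinates in which $Z=\{y=0\}$ and $s=G\,dx\wedge dy$, the integrand is a constant multiple of $G\,\partial_{\ov{x}}X^y\,dx\wedge d\ov{x}$. So $s$ is holomorphic, by Weyl's lemma. The integrand is then a constant multiple of $d(\iota_Xs)$. Taking $X$ to be a cut-off of an element of $\mathcal{X}_p$, Stokes' theorem gives (\ref{obstruction}). Thus $s$ is an obstruction.

In case (a) it follows that $s=0$. In case (b), $s$ is a constant multiple of $\theta$. But $\theta(e_1,e_2)$ is a fixed nonzero multiple of the Hermitian product of $\theta$ and $\kappa$, so (\ref{normalization}) gives $\int_Z\chi_0\langle\theta,s\rangle\,d\mu_Z=0$. Again $s=0$.

Next let $X$ equal $x\partial_x+y\partial_y$ near each singular point, so that $\partial X$ is the identity at these points. The limit (\ref{limit}) is zero, so (\ref{firstvar}) gives $\re\int\langle\partial X(v),v\rangle\,dW=o(\delta)$. Since $\delta^{-1}|v|^2W$ accumulates only over $\Sing Z$, this means that $\E=o(\delta)$.

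Finally, work in any chart and let $\phi\in C_c^2(D_3)$ with $\|\phi\|_{C^2}\le1$. Its Cauchy transform $\Phi$ satisfies $\|\Phi\|_{C^1}\le C$. If $\chi$ is supported in $D_4$ and equals 1 on $D_3$, then $\phi=(\chi\Phi)_{\ov{x}}-\Phi\chi_{\ov{x}}$. By (\ref{dbarnu}) and (\ref{szero}),
$$\|\nu_k\|_*\le C(\gamma+\E)+C\,\E(\{3\le|x|\le4\})^{1/2}=o(\delta).$$
So every term on the right of (\ref{delta}) is $o(\delta)$, which is impossible. Q.E.D.
\end{proof}

\noindent
{\bf Proof of Theorem 2} \ Take $\beta$ from Proposition \ref{propcore}. If (i) or (ii) fails for every $\ep_1$ and $C$, there is a sequence satisfying (\ref{standing}) with $\gamma=o(\E)$ or $\gamma=o(\E^{1-\beta})$ respectively. These relations are preserved by the normalization in section 3. The first contradicts $\E\le\delta\le C\gamma$. If all the singularities are double points, then (\ref{compactK}) and Propositions \ref{propcore} and \ref{propdelta} give
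$$\E\le C\delta^2+C\E^\beta\delta\le C\E^\beta\gamma,$$
which contradicts the second. Q.E.D.

\heading{Convergence of the flow}

\noindent
{\bf Proof of Theorem 1} \ Put $\E(t)=\mu_t(M)-\mu_Z(M)$ and $\gamma(t)=\|H\|_{L^2(\mu_t)}$. Brakke's inequality states that for $0\le\phi\in C^1(M)$ and $t\le t'$,
$$\int\phi\,d\mu_{t'}-\int\phi\,d\mu_t\le\int_t^{t'}\!\!\int\left(-\phi|H|^2+\mg(\nabla\phi,H)\right)d\mu\,dt.$$
With $\phi=1$, we see that $\E$ is nonincreasing and that $\E'\le-\gamma^2$ almost everywhere. The cycles $T_t$ show that $\E\ge0$. Using the functions $1\pm\phi$, with $|\phi|\le1$ and $|\nabla\phi|\le1$, we obtain
\begin{equation} \label{distance}
d(\mu_t,\mu_{t'})\le\E(t)+C_0\int_t^{t'}\gamma\,dt.
\end{equation}

Assume $\ep_0\le\ep_1/4$, and let $[0,t_1)$ be the maximal interval on which $C_0\int_0^t\gamma<\ep_1/2$. Since $\E(0)<\ep$, (\ref{distance}) shows that $d(\mu_t,\mu_Z)<\ep_1$ on this interval. So Theorem 2(ii) applies at almost every time in it. Where $\E>0$ we get
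$$\gamma\le C\gamma^2\E^{\beta-1}\le-C(\E^\beta)',$$
and once $\E=0$ we have $\gamma=0$ almost everywhere. As $\E^\beta$ is monotone,
\begin{equation} \label{length}
\int_t^{t_1}\gamma\,dt\le C\E(t)^\beta\le C\ep^\beta.
\end{equation}
For small $\ep_0$ this forces $t_1=\infty$.

The inequality $\E'\le-c\,\E^{2-2\beta}\le-c\,\E^2$ now gives $\E(t)\le C/t$. By (\ref{distance}) and (\ref{length}), $\mu_t$ converges as $t\rightarrow\infty$, with the stated bounds. By (F3) the limit is the area measure of a complex curve. Q.E.D.

\bigskip
\noindent
{\bf Remark} \ Along the H-flow (\ref{Hflow}),
$$\frac{d}{dt}\int\phi\,d\mu=\int\lambda^2\left(-\phi|H|^2+\mg(\nabla\phi,H)\right)d\mu.$$
For the Special H-flow, $\lambda$ remains between its initial minimum and maximum (\cite{SoWe}, Theorem 2). So the proof above applies, with constants depending also on these two numbers. Here $Z$ may be complex for any of the complex structures on $M$. A Special H-flow which starts close to $Z$ therefore stays close for as long as it exists. If it exists for all time, its area measures converge to that of a complex curve.
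\bigskip

We next verify the hypothesis of Theorem 1 in the examples mentioned in the introduction. Recall that the gonality of a compact Riemann surface is the least degree of a nonconstant meromorphic function on it.

\begin{proposition} \label{propexamples}
Let $Z$ be a reduced curve whose singularities are nodes and ordinary cusps. Then $Z$ is unobstructed in each of the following cases.
\begin{enumerate}
\item[(i)] Every irreducible component $Z_i$ has fewer than $c_1(M)\cdot Z_i$ cusps.
\item[(ii)] $M$ is hyperk\"ahler, $Z$ is irreducible, and the number of cusps is less than the gonality of the normalization of $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write an obstruction locally as $s=G\,dx\wedge dy$. Condition (\ref{obstruction}) says that $G\alpha$ has total residue zero for every germ $\alpha$ of a holomorphic 1-form on $M$. At a node $xy=0$, the forms $x^ldx$ and $y^ldy$ show that $G$ extends holomorphically to each branch. At a cusp $(x,y)=(z^2,z^3)$, we can take $\alpha$ to restrict to $z^ldz$ for any $l\ge1$, so $G$ has at most a simple pole.

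Thus $s$ is a section of $K_M$ over the normalization, with at most simple poles over the cusps. In case (i) it is a section of a line bundle of negative degree on each component, so it vanishes. In case (ii), $s/\theta$ is a meromorphic function of degree less than the gonality, so it is constant. Q.E.D.
\end{proof}

\noindent
{\bf Proof of Theorem 3} \ On a K3 surface, homologous effective divisors are linearly equivalent. In case (i), the effective cycles in the class $A$ are therefore the fibers, which are irreducible and at worst nodal.

In case (ii) they are the preimages of lines. A line which is not transverse to a general sextic is simply tangent at one or two points, or is an ordinary inflectional tangent, and it is transverse elsewhere. So its preimage is an irreducible curve of arithmetic genus two, with either at most two nodes or a single ordinary cusp. In the last case the normalization is elliptic and has gonality two.

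By Proposition \ref{propexamples}, Theorem 1 applies to all of these curves. If no $\ep$ worked, there would be a sequence of flows which do not converge to complex curves and whose initial excess tends to zero. By (F3), a subsequence of the initial measures converges to the area measure of one of these curves. This contradicts Theorem 1. Q.E.D.

\heading{Minimal spheres near a cuspidal fiber}

We now prove Theorem 4. Let $a(t)$ and $b(t)$ be general polynomials of degrees 8 and 12 vanishing at $t=0$. For small $\zeta\in\mathbb{C}$, the Weierstrass equations
$$y^2=x^3+(a(t)+\zeta)\,x+b(t)$$
define a smooth family of elliptic K3 surfaces $M_\zeta$. The surface $M_0$ has a cuspidal fiber over $t=0$, and its other singular fibers are irreducible and nodal. For $\zeta\neq0$, the double zero at $t=0$ of the discriminant $4(a+\zeta)^3+27b^2$ splits into two simple zeros. So $M_\zeta$ is as in Theorem 3(i).

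Identify the $M_\zeta$ smoothly, and choose K\"ahler classes depending smoothly on $\zeta$. By Yau's theorem \cite{Ya} and the implicit function theorem, the Ricci-flat forms $\omega_\zeta$ in these classes depend smoothly on $\zeta$.

A singular fiber has the form $y^2=(x-e)^2(x+2e)$, and is normalized by
$$z\mapsto(z^2-2e,\ z^3-3ez).$$
So as $\zeta\rightarrow0$, the normalizations $f_\zeta^\pm:S^2\rightarrow M_\zeta$ of the two nodal fibers near $t=0$ converge smoothly to the normalization $f_0$ of the cuspidal fiber.

Consider the functional
$$\mathcal{F}_\zeta(f)=\frac12\int_{S^2}|df|^2-\int_{S^2}f^*\omega_\zeta.$$
It is nonnegative, vanishes exactly on holomorphic maps, and is invariant under the M\"obius group. Since $f_0$ is injective, this group acts freely and properly near its orbit. We restrict $\mathcal{F}_\zeta$ to the slice of maps $\exp_{f_0}\xi$, where $\xi$ is small in $C^{2,\alpha}$ and $L^2$-orthogonal to the orbit. Critical points on the slice are harmonic maps.

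The Hessian of $\mathcal{F}_0$ at $f_0$ is the Jacobi operator, which is elliptic and self-adjoint. Lyapunov-Schmidt reduction gives a closed finite-dimensional ball $B$, centered at $0$, and embeddings of $B$ in the slice depending smoothly on $\zeta$. The restrictions $G_\zeta:B\rightarrow[0,\infty)$ of $\mathcal{F}_\zeta$ have the same critical points near $f_0$ as $\mathcal{F}_\zeta$.

A holomorphic sphere in the fiber class is the normalization of a singular fiber. So if $B$ is small, $G_0$ vanishes only at $0$. For small $\zeta\neq0$, the function $G_\zeta$ vanishes at exactly two points, corresponding to $f_\zeta^\pm$, and these tend to $0$. Also $G_\zeta\ge c>0$ on $\partial B$.

Let $c_\zeta$ be the infimum, over paths in $B$ joining the two zeros, of the maximum of $G_\zeta$ along the path. It is positive because the zeros are isolated, and the straight path shows that $c_\zeta\rightarrow0$. The set $\{G_\zeta\le c/2\}$ is compact and lies in the interior of $B$. By the mountain pass lemma, $c_\zeta$ is therefore a critical value.

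The corresponding map is a harmonic sphere in the fiber class, and so a conformal branched minimal immersion. Its area equals its energy, which is $\omega_\zeta\cdot A+c_\zeta$. Taking a sequence $\zeta_j\rightarrow0$ with $\zeta_j\ne0$ proves the theorem. Q.E.D.

\end{document}
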